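# Tuza's saturation conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Tuza conjectured in 1986 that sat(n,F)/n converges for every graph F. We give an explicit counterexample on 477 vertices. We also disprove Pikhurko's hypergraph version of the conjecture in every uniformity. Finally, we show that no algorithm decides whether sat(n,F)/n converges, and that no algorithm approximates its lower or upper limit.

## 1. Introduction

An r-uniform hypergraph (*r-graph*) G is *F-saturated* if it contains no copy of F, but adding any missing edge creates one. The least number of edges in such a G on n vertices is sat(n,F). Kászonyi and Tuza [9] proved sat(n,F) = O(n) for graphs, and Pikhurko [11] proved sat(n,F) = O(n^{r−1}) for r-graphs.

Saturation problems are often sensitive to divisibility. For example, the Berge five-star spectrum found by Cao, Lai and Wang [4] depends on n modulo 5, because of complete five-vertex components. That effect involves boundedly many edges. The following conjectures say that, for a single forbidden F, such effects never reach the leading term.

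**Conjecture (Tuza [15, 16]).** For every graph F, the sequence sat(n,F)/n converges.

**Conjecture (Pikhurko [11]; see [1]).** For every r-graph F, the sequence sat(n,F)/n^{r−1} converges.

Calbet and Freschi [2] call the first "arguably the main open problem in the area of graph saturation". The best previous results are as follows.

- Tuza's conjecture holds when liminf sat(n,F)/n < 1. This is due to Truszczyński and Tuza [14], with a corrected proof in [2].
- Convergence can fail when a *family* is forbidden. Pikhurko [12] found such a family of four graphs, and Chakraborti and Loh [5] found one of three graphs. Behague [1] found such a family of four r-graphs for each r ≥ 3.
- The analogous conjecture for weak saturation is true, by Shapira and Tyomkyn [13].

We disprove both conjectures.

**Theorem 1.** There is a graph F on 477 vertices such that

- sat(n,F) = (66.5 + o(1))n for n ≡ 16 (mod 102), and
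- sat(n,F) > (66.5 + 1/540)n for all other sufficiently large n.

**Theorem 2.** For every r ≥ 3 there is an r-graph F such that sat(n,F)/n^{r−1} does not converge.

The Erdős–Stone–Simonovits theorem computes the Turán density of a graph from its chromatic number. Our third result shows that saturation has no computable counterpart of that formula, even if the limit is replaced by a lower or upper limit.

**Theorem 3.**

1. No algorithm decides, given a graph F, whether sat(n,F)/n converges.
2. No algorithm, given a graph F and a rational δ > 0, computes liminf sat(n,F)/n to within δ. The same holds for limsup.

**Method and credit.** Pikhurko's family [12] contains two m-cliques joined by an edge, together with graphs that prevent m-cliques from overlapping. A sparse saturated graph then splits into m-cliques, which constrains n modulo m. We use the same mechanism, as do [1, 5].

The new ingredient is a way to make one graph behave like a family. We build F from pieces so that every sufficiently sparse F-saturated graph has a set S of a prescribed size joined to all other vertices. The set S, together with the many cliques outside it, can host all the pieces but one, and the omitted piece can be varied. Thus several pieces are forbidden outside S at once. Our degree count is related to those in [3, 5].

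**Notation.** Subgraphs need not be induced. We write G ∨ H for the join, G ⊔ H for the disjoint union, and N[Y] for the closed neighbourhood of Y. We use the following fact several times.

**Observation 4.** Let Z ⊆ Q ∩ Q′. Suppose |Z| ≤ a ≤ |Q|, |Z| ≤ a′ ≤ |Q′| and a + a′ − |Z| ≤ |Q ∪ Q′|. Then some a-subset of Q and some a′-subset of Q′ meet exactly in Z.

To see this, choose the first subset to contain Z and as much of Q∖Q′ as possible. Enough of Q′ remains for the second.

## 2. Making one graph act as a family

Fix positive integers m, t, k, and put

$$s=kt,\qquad c=s+\frac{m-1}{2},\qquad \varepsilon=\frac1{8c+8}.$$

A *system* consists of disjoint graphs H₀,…,H_k, called *pieces*, and sets X_i ⊆ V(H_i) of t *marked* vertices each. Every piece is either a *bridge piece*, with one distinguished edge u_iv_i called its *bridge*, or an *obstruction*. We require:

- **(A)** Every component of H_i − X_i has at most m vertices.
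- **(B)** Every edge of H_i other than its bridge lies in a clique of H_i of order at least m/2 + s + 2.
- **(C)** If x ∈ X_i has δ(x) neighbours in X_i, then δ(x) ≥ 2 and d_{H_i}(x) + δ(x) ≥ m + 2.
- **(D)** In a bridge piece, u_i and v_i are marked, u_iv_i is a cut edge, and the component of u_i in H_i − u_iv_i is K_m.
- **(E)** If H_i is a bridge piece and H_j is an obstruction, then H_i[X_i] is isomorphic to a subgraph of H_j[X_j].

The *graph F of the system* is the union of the pieces together with all edges between X_i and X_j for i ≠ j. Put X = X₀ ∪ … ∪ X_k, so that |X∖X_i| = s.

**Lemma 5.** Let G = G[S] ∨ D, where G[S] contains a copy of F[X∖X_j]. If D contains a copy of H_j and |V(F)| copies of K_m, all disjoint, then G contains F.

*Proof.* Put H_j on its copy and X∖X_j in S. By (A), the components of the graphs H_i − X_i with i ≠ j fit into separate copies of K_m. All remaining edges of F join S to D. ∎

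The next lemma shows that every edge other than a bridge is expensive to create.

**Lemma 6.** Let xx′ be an edge of F that is not the bridge of a piece. Let T ⊆ V(F)∖{x,x′} meet every x–x′ path of length two or three in F. Then one end, say x, satisfies

$$|N_F(x)\cap T|\ge s+1\qquad\text{and}\qquad d_F(x)-1+|N_F(x)\cap T|\ge 2c+1 .$$

*Proof.* Note that 2c + 1 = 2s + m. If xx′ lies in a piece, then by (B) its ends have at least m/2 + s common neighbours. These all lie in T, and both inequalities follow.

Now let x ∈ X_i and x′ ∈ X_j with i ≠ j. For any y ∈ X_i∖{x} and y′ ∈ X_j∖{x′}, the sequence x y′ y x′ is a path. So T contains X_i∖{x} or X_j∖{x′}. By symmetry, assume the latter.

The set T also contains all common neighbours of x and x′. These include the s − t vertices of X∖(X_i ∪ X_j) and the δ(x) neighbours of x in X_i. Hence

$$|N_F(x)\cap T|\ge (t-1)+(s-t)+\delta(x)=s-1+\delta(x).$$

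Since d_F(x) = s + d_{H_i}(x), both inequalities follow from (C). ∎

**Proposition 7.** Let n be sufficiently large, and let G be an F-saturated graph on n vertices with e(G) ≤ (c + ε)n. Then e(G) ≥ cn − o(n). Moreover, there is an s-set S such that D = G − S has the following properties.

1. D has Ω(n) components isomorphic to K_m.
2. For every z ∈ V(D) there is a non-edge zy of D such that D + zy contains a bridge piece with zy as its bridge.
3. D contains no obstruction.

*Proof.* Let U be the set of vertices of degree greater than n^{1/4}, so |U| = O(n^{3/4}). For y ∉ U put

$$w(y)=d(y)+|N(y)\cap U|.$$

Each edge contributes at most 2 to these weights, so Σ_{y∉U} w(y) ≤ 2e(G).

Call two vertices outside U *far* if their distance in G − U is at least four. Each vertex outside U is far from all but O(n^{3/4}) vertices. Call y ∉ U *tight* if it has exactly s neighbours in U and N[y]∖U is a clique of order m. A tight vertex has weight 2c.

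**Claim.** *If y and y′ are far and both have weight at most 2c, then they have at least s common neighbours in U, and one of them is tight.*

Take a copy of F in G + yy′. It uses the edge yy′. The set T = V(F) ∩ U meets every y–y′ path of length two or three. By the second inequality of Lemma 6, yy′ must be the bridge of some H_i, say with y = u_i.

The s vertices of X∖X_i are common neighbours of y and y′, so they lie in U. By (D), y has m − 1 further neighbours forming a clique. Thus w(y) ≥ (s + m − 1) + s = 2c. Equality holds, and this forces y to be tight. The claim follows.

*Most vertices are tight.* By the claim, no two non-tight vertices of weight at most 2c are far, so there are only O(n^{3/4}) of them. Let τ count the tight vertices, and let h count the vertices of weight at least 2c + 1. Then τ + h = n − o(n), and

$$2(c+\varepsilon)n\ \ge\ 2e(G)\ \ge\ 2c\tau+(2c+1)h\ =\ 2cn+h-o(n).$$

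Hence e(G) ≥ cn − o(n) and τ ≥ (1 − 2ε − o(1))n.

By the claim, far tight vertices have the same neighbours in U. Any two tight vertices are far from a common third tight vertex. So all tight vertices have the same s-set S of neighbours in U.

*Property 1.* The non-tight vertices outside U have total weight, and hence total degree, at most

$$2(c+\varepsilon)n-2c\tau\le(2+4c)\varepsilon n+o(n).$$

Therefore at least (1 − (4+4c)ε − o(1))n = (1/2 − o(1))n tight vertices y have only tight neighbours outside U. For each such y, the clique N[y]∖U is a component of D = G − S.

*Property 2.* Let z be any vertex of D, and choose y in a K_m-component of D that does not contain z. Take a copy of F in G + zy. The s-set S separates z from y in G. By the first inequality of Lemma 6, zy must be the bridge of some H_i. The s vertices of X∖X_i are common neighbours of z and y, so they are exactly the vertices of S. Hence H_i lies in D + zy.

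*Property 3.* The preceding paragraph also shows that every z ∈ V(D) is adjacent to all of S, and that G[S] contains F[X∖X_i] for some bridge piece H_i. By (E), G[S] contains F[X∖X_j] for every obstruction H_j. If D contained H_j, then property 1 and Lemma 5 would give a copy of F in G. ∎

For the upper bounds, call a t-subset Y of X *mixed* if it meets at least two of the sets X_i. Put

$$\beta=\min\{|N_F[Y]|: Y\text{ mixed}\}-s .$$

**Proposition 8.** Let D₀ be a fixed, possibly empty, graph. Suppose that for all large q the graph D = D₀ ⊔ qK_m has these properties:

- **(a)** D contains no piece.
- **(b)** Every ball of radius three in D has fewer than β vertices.
- **(c)** Adding any edge from one of the q cliques to a vertex outside that clique creates a piece.

Then sat(n,F) ≤ cn + O(1) for n ≡ s + |V(D₀)| (mod m).

*Proof.* Let G = K_s ∨ D, which has cn + O(1) edges. Suppose G contains F, and let T be the set of vertices of F placed in K_s. Then |X∖T| ≥ t.

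If X∖T lies in a single X_i, then T = X∖X_i. So H_i lies in D, contrary to (a). Otherwise X∖T contains a mixed set Y. Since F[Y] has diameter at most two, N_F[Y]∖T lies in a ball of radius three in D, contrary to (b). Thus G is F-free.

Extend G to a maximal F-free graph on the same vertex set. By (c) and Lemma 5, every added edge lies inside D₀, so only O(1) edges are added. ∎

## 3. The counterexample

*Proof of Theorem 1.* Take m = 102, k = 2 and t = 8. Then s = 16, c = 66.5, ε = 1/540 and m/2 + s + 2 = 69. Use these pieces.

| Piece | Description | Order | Marked vertices |
|---|---|---|---|
| H₀ | two disjoint copies of K₁₀₂ joined by an edge uv | 204 | four in each clique, including u and v |
| H₁ | two copies of K₆₉ sharing 35 vertices | 103 | eight shared vertices |
| H₂ | K₁₀₂ and K₆₉ sharing one vertex | 170 | eight in the K₁₀₂, including the shared vertex |

Here H₀ is a bridge piece with bridge uv, and H₁ and H₂ are obstructions. The graph F is obtained by joining every two marked vertices in different pieces. It has 477 vertices.

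Conditions (A), (B) and (D) are immediate. Every marked vertex has at least 101 neighbours in its piece, at least three of them marked, which gives (C). Both X₁ and X₂ are cliques, which gives (E).

*The case n ≡ 16 (mod 102).* Apply Proposition 8 with D₀ empty. Each piece is connected and has more than 102 vertices, so (a) holds. We have β ≥ 2·102 − 16 > 102, so (b) holds. An edge between two cliques creates H₀, so (c) holds. With the lower bound in Proposition 7, this gives sat(n,F) = (c + o(1))n.

*All other large n.* Suppose sat(n,F) ≤ (c + ε)n, and take D from Proposition 7. By property 2, every vertex of D lies in a K₁₀₂ in D.

Suppose two distinct such cliques share j ≥ 1 vertices. If j ≤ 34, the second has at least 68 vertices outside the first, so D contains H₂. If j ≥ 35, then D contains H₁ by Observation 4, since the union has at least 103 vertices. Both cases contradict property 3.

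So these cliques partition V(D), and 102 divides n − 16. This is a contradiction. ∎

## 4. Hypergraphs

Fix r ≥ 3, and in this section put

$$s=3r,\qquad m=30r,\qquad d=m-r+1,\qquad c=s+d/r .$$

A *face* is an (r−1)-set. For a face f, let N(f) be the set of vertices x such that f ∪ {x} is an edge. A *clique* is a set all of whose r-subsets are edges. An *apex* of an r-set e is a vertex outside e that lies in N(f) for every face f ⊂ e.

### 4.1 The r-graph F

The edges of F are one edge e₀ and all r-subsets of the following cliques.

1. For each face f ⊂ e₀, take an m-clique A_f ⊃ f. The sets A_f∖f are disjoint from each other and from e₀. Choose f ⊂ A′_f ⊂ A_f with |A′_f| = r + 1, and put X₀ = ⋃_f A′_f. Then |X₀| = s.
2. On new vertices, take an m-clique B and subsets W ⊂ X₁ ⊂ B with |W| = r − 2 and |X₁| = s. Using further new vertices, take cliques C and C′ whose orders differ by at most one, with
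   $$C\cap B=C'\cap B=W,\qquad |C\cap C'|=r-1,\qquad |C\cup C'|=m+1 .$$
3. Make X₁ ∪ A′_f a clique for each face f ⊂ e₀.
4. Call a face *crossing* if it lies in X₀ ∪ X₁ and meets both sets. For each crossing face g, add r² cliques of order m, called *petals*. Each consists of g and d new vertices of its own.

Every vertex of X₁ is an apex of e₀. Every other edge has at least s + 1 apexes. Moreover, every other edge lies in a clique of order at least m/2 or contains a crossing face.

### 4.2 An embedding lemma

A nonempty family of m-sets, called *blocks*, is *rich* if any two blocks share at most r − 2 vertices, and every (r−2)-subset of a block lies in more than |V(F)| blocks. A rich family has the following property.

(∗) If V is a subset of a block, |V| ≤ r − 2 and |Z| ≤ |V(F)|, then some block contains V and avoids Z∖V.

To prove this, extend V to an (r−2)-set V′ inside its block. The blocks through V′ are disjoint outside V′, so one of them, Q, avoids Z∖V′. Now extend V to an (r−2)-set using vertices of Q∖V′, and apply the same argument once more.

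**Lemma 9.** Let G be an r-graph and S an s-set of its vertices. Suppose there is a rich family of blocks in V(G)∖S such that Q ∪ S is a clique for every block Q. Then G contains F in each of the following cases.

- **(a)** Every face avoiding S lies in a block, and some edge e avoiding S lies in no block.
- **(b)** Some (r−2)-subset of a block lies in two distinct m-cliques of G − S that have a further common vertex.

*Proof.* In case (a), the faces of e lie in r distinct blocks. Any two of these share r − 2 vertices of e, and hence nothing else. Map e₀ to e, the sets A_f to these blocks, and X₁ to S.

In case (b), use Observation 4 to map C and C′ into the two cliques, with W going to the given (r−2)-set. Use (∗) to map B onto a block that meets the image of C ∪ C′ only in that set. Map X₀ to S.

In both cases, all edges among the vertices embedded so far are present in G. The remaining vertices fall into groups:

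- in both cases, the new vertices of each petal;
- in case (a), the sets B∖X₁ and (C ∪ C′)∖W;
- in case (b), the sets A_f∖X₀.

For each group P, the edges meeting P use only P, vertices mapped to S, and a set V of at most r − 2 other embedded vertices. The set V is empty unless P comes from a petal. Its image lies in a block, and |P| + |V| ≤ m. By (∗), we can embed the groups one at a time, placing each on unused vertices of a block through the image of V. ∎

### 4.3 The upper bound

We use Keevash's theorem [10]. If ν is sufficiently large and $\binom{m-i}{r-1-i}$ divides $\binom{\nu-i}{r-1-i}$ for 0 ≤ i ≤ r − 2, then some family of m-subsets of a ν-set covers every face exactly once. The divisibility conditions hold when ν ≡ m (mod m!). For large ν such a family is rich.

Add an s-set S and put n = ν + s. Let G consist of all r-sets that meet S or lie in a block. Then

$$e(G)=(c+o(1))\binom n{r-1}.$$

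By Lemma 9(a), adding any missing edge creates F.

Suppose G contains F, and let T be the set of vertices of F placed in S. A face avoiding S lies in s + d edges of G, whereas a crossing face lies in at least r²d edges of F. So T meets every crossing face.

The set (X₀ ∪ X₁)∖T has at least s vertices and contains no crossing face, so it cannot meet both X₀ and X₁. Thus T = X₁ or T = X₀. Accordingly, either ⋃A_f or C ∪ C′ is embedded in G − S. Edges of G − S that share a face lie in the same block, so this set lies in one block. That is impossible, because it has more than m vertices.

Hence sat(n,F) ≤ (c + o(1))$\binom n{r-1}$ for infinitely many n.

### 4.4 The lower bound

Put M = $\binom n{r-1}$. Let η > 0 be sufficiently small in terms of r, and let n be sufficiently large. Suppose G is an F-saturated r-graph on n vertices with e(G) ≤ (c + η)M. We show that

$$m-r+2\ \text{ divides }\ n-s-r+2. \tag{1}$$

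Since (1) fails for infinitely many n, this and Section 4.3 prove Theorem 2. Implied constants below depend only on r.

*Typical sets.* Let U be the set of vertices of degree greater than n^{r−3/2}, so |U| = O(√n). By the Kruskal–Katona theorem, a vertex x is an apex of O(deg(x)^{r/(r−1)}) r-sets. Summed over x ∉ U, this is o(n)·e(G) = o(n^r).

Call an r-set *typical* if it is not an edge, avoids U, and has all its apexes in U. Then all but o(n^r) of the r-sets are typical.

*Weights.* For a face f avoiding U put

$$w(f)=|N(f)\cap U|+\tfrac1r|N(f)\setminus U|,$$

and put w(f) = 0 for all other faces. Then Σ_f w(f) ≤ e(G). Call a face f avoiding U *tight* if

- S_f = N(f) ∩ U has size s and f ∪ S_f is a clique, and
- Q_f = f ∪ (N(f)∖U) is a clique of order m.

A tight face has weight c, and Q_f is the only m-clique of G − U containing it.

For an r-set e, let w(e) be the sum of the weights of its faces. Let e be typical, and consider its role in a copy of F in G + e.

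- If e lies in a clique of order at least m/2, each of its faces has weight at least m/2 − r > c.
- If e contains a crossing face, that face has weight at least (r²d − 1)/r > rc.
- If e is e₀, then X₁ lies in U, and each face of e has weight at least s + d/r = c. If equality holds for all r faces, they are all tight and have the same set S_f.

So for typical e, either w(e) ≥ rc + 1/r, or all faces of e are tight with a common S_f and w(e) = rc. The mean of w(e) over all r-sets is (r/M)Σ_f w(f) ≤ r(c + η). Therefore the second alternative holds for all but an O(η) fraction of the r-sets.

*A common set S.* Choose distinct vertices v₁,…,v_{2r−2} uniformly at random. Each of the r − 1 windows of r consecutive vertices is a uniformly random r-set, and consecutive windows share a face. So with probability 1 − O(η), the faces {v₁,…,v_{r−1}} and {v_r,…,v_{2r−2}} are tight and have the same set S_f.

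Fix the first face by averaging. We obtain an s-set S ⊆ U such that all but O(η)M faces are tight with S_f = S. Call these faces *good*, and all others *bad*. The bad faces have total weight at most (c + η)M − c(1 − O(η))M = O(η)M.

*A rich family.* There are Ω(M) distinct cliques Q_f with f good. Suppose one of them, Q, contains a bad face. Then it contains a good face f′ and a bad face g whose union is an edge, and Q = Q_{f′}. There are at most r² Σ_{g bad} w(g) = O(η)M such pairs (f′,g).

Since η is small, Ω(M) of the cliques Q_f therefore contain only good faces. Call them blocks. Two blocks share no face, and Q ∪ S is a clique for every block Q.

While some (r−2)-set lies in at least one but at most |V(F)| blocks, delete the blocks containing it. This removes O(n^{r−2}) blocks in total and leaves a rich family.

*Divisibility.* Fix an (r−2)-subset W₀ of a block, and let z be any vertex outside S ∪ W₀. Choose a block Q ⊃ W₀ with z ∉ Q, and a vertex y ∈ Q∖W₀.

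For every y′ ∈ Q∖W₀ we have N(W₀ ∪ {y′}) ⊆ S ∪ Q, so W₀ ∪ {y′,z} is not an edge. It follows that e = W₀ ∪ {y,z} is not an edge, and that all its apexes lie in S.

Every edge of F other than e₀ has more than s apexes. So in a copy of F in G + e, the edge e is e₀ and X₁ = S. In particular, W₀ ∪ {z} lies in an m-clique of G − S.

By Lemma 9(b), the m-cliques of G − S through W₀ are disjoint outside W₀. They therefore partition V(G)∖(S ∪ W₀) into sets of size m − r + 2. This proves (1), and with it Theorem 2. ∎

## 5. Undecidability

A *Wang tile* is a unit square with coloured sides. In a tiling, tiles are translated but not rotated, and adjacent sides must have the same colour. Gurevich and Koryakov [8] proved that no algorithm decides whether a finite set 𝒯 of Wang tiles admits a doubly periodic tiling of the plane. Theorem 3 therefore follows from the next statement.

**Theorem 10.** From 𝒯 one can compute graphs F, F′ and rationals c, ε > 0 with the following properties.

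- If 𝒯 has a periodic tiling, then sat(n,F)/n and sat(n,F′)/n both tend to c.
- Otherwise sat(n,F)/n diverges, and liminf sat(n,F′)/n ≥ c + ε.

### 5.1 Tilings as neighbourhood conditions

This step is a routine encoding. See [6] for a related undecidability result about prescribed neighbourhoods.

A *ρ-ball* is a rooted graph of maximum degree at most five in which every vertex is within distance ρ of the root, and every vertex at distance less than ρ has degree five. Given a set ℛ of ρ-balls, call a finite nonempty graph *valid* if the induced ball of radius ρ about each vertex belongs to ℛ. For ρ ≥ 1, valid graphs are 5-regular.

**Lemma 11.** From 𝒯 one can compute ρ ≥ 1 and ℛ with these properties. If a valid graph exists, then 𝒯 has a periodic tiling. If 𝒯 has a periodic tiling, then there are two valid graphs whose orders differ by two.

*Proof.* For q ≥ 4 define a graph J_q as follows. Take the circulant graph on ℤ_{2q} with differences ±1, ±2, q. Delete the edges {0,q} and {1,q+1}, and join a new vertex, the *tip*, to their four ends. The graph J_q is 2-connected and has 2q + 1 vertices. Its tip has degree four, and all its other vertices have degree five.

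Number the *labels* in 𝒯 × ℤ₃ × ℤ₃ as ℓ = 2, 3, …. Say that a vertex x *has label ℓ* if it is adjacent to the tip of a copy of J_{2ℓ} or J_{2ℓ+1} that does not contain x. A vertex with a label is a *cell*. Let ρ₀ be the largest order of a graph J_q used. Impose these rules.

1. Every vertex is within distance ρ₀ of a cell, and every cell has exactly one label.
2. A cell x with label (θ,i,j) has exactly one neighbour σ(x) with a label of the form (·,i+1,j), and exactly one neighbour π(x) with a label of the form (·,i,j+1).
3. The tile of σ(x) fits to the right of θ, the tile of π(x) fits above θ, and σπ(x) = πσ(x).

Whether the rules hold at a vertex is determined by the ball of radius ρ = 2ρ₀ about it. Let ℛ be the set of ρ-balls whose roots obey the rules.

In a valid graph, σ and π are commuting maps on the finite nonempty set of cells. They restrict to permutations of the eventual image of σπ. Take x in that image, and place the tile of σ^iπ^j(x) at (i,j) ∈ ℤ². This is a periodic tiling.

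Conversely, a periodic tiling gives a tiling of a torus grid ℤ_L², where 3 divides L and L > ρ₀. Give each grid vertex the label ℓ formed by its tile and its coordinates modulo 3, and join it to the tip of its own copy of J_{2ℓ}. The resulting graph is 5-regular.

In a 5-regular graph, a copy of J_q that gives a vertex a label is attached to the rest by a single cut edge. Here the only cut edges are the attaching edges, and the side containing the grid is too large to be such a copy. So the cells and their labels are exactly the intended ones, and the graph is valid. Replacing one J_{2ℓ} by J_{2ℓ+1} gives a valid graph with two more vertices. ∎

### 5.2 The two systems

Let m be a large multiple of 3 that is not divisible by 7, and put a = 2m/3. To *hang a clique* at a vertex means to add a − 1 new vertices that form a clique with it.

For a graph Γ of maximum degree at most five, define Γ* as follows. Take an (m−1)-clique Q_x for each vertex x. For each edge xy, identify one vertex of Q_x with one vertex of Q_y, using different vertices for different edges. Then |V(Γ*)| = (m−1)|V(Γ)| − e(Γ).

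The *basic obstructions* are:

- **(O1)** two a-cliques with m + 1 vertices in total, so sharing m/3 − 1 vertices;
- **(O2)** an (m−1)-clique and an a-clique sharing exactly two vertices;
- **(O3)** K_m minus an edge, with one clique hung at a vertex (there are two such graphs);
- **(O4)** an (m−1)-clique with two cliques hung at the same vertex;
- **(O5)** an (m−1)-clique with six cliques hung at distinct vertices.

Each *basic bridge piece* consists of a K_m containing u, and a bridge uv to a disjoint graph of one of these kinds:

- **(B1)** another K_m;
- **(B2)** R*, where R ∈ ℛ has root x and v ∈ Q_x. For each R we take six choices of v: the five identified vertices of Q_x and one other vertex.

These give the system for F. The system for F′ is the same, except that (B1) has an extra component, the *seed*. It consists of two (m−1)-cliques sharing one vertex.

*Marks.* We mark t₀ vertices in each basic graph, where t₀ is large but independent of m.

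- In (O1), mark t₀ shared vertices.
- In each other obstruction, mark a t₀-subset of an (m−1)-clique, including all vertices shared with the a-cliques.
- In a bridge piece, first mark disjoint 5-sets, each inside a clique of order at least m − 1. Choose them to cover v and all shared vertices of R* or of the seed. Then bring the total to t₀ by marking at least five vertices, including u, in the K_m containing u.

To obtain the pieces, add to each basic graph 79 disjoint copies of K_m, each with t₀ marked vertices. Thus t = 80t₀. The numbers k, t and s do not depend on m, and we use the same values for both systems.

Conditions (A) and (D) hold by construction. Condition (B) holds once a ≥ m/2 + s + 2. Each marked vertex has degree at least m − 2 and at least four marked neighbours in its piece, which gives (C). The marks of each basic obstruction form a clique, which gives (E).

Any t marked vertices meet at least 80 components of pieces, so β ≥ 80(m−1) − s. We take m large enough that this exceeds 72m. All requirements on m are explicit, so F, F′ and the numbers c, ε of Section 2 are computable from 𝒯.

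### 5.3 If a periodic tiling exists

Let D₀ be a nonempty disjoint union of graphs Γ* with Γ valid. We check the conditions of Proposition 8 for D = D₀ ⊔ qK_m, in both systems.

*Condition (a).* Each vertex of Γ* lies in at most two of the cliques Q_x, and two of these share at most one vertex. It follows that every clique of order at least four in D lies in some Q_x or in a K_m-component. Two such cliques that share two vertices lie in the same one. This excludes (O1) and (O2).

It also shows that K_m, or K_m minus an edge, occurs only on the vertex set of a K_m-component. This excludes (O3) and all bridge pieces.

In a copy of (O4) or (O5), the (m−1)-clique would be some Q_x. The hung cliques would lie in distinct cliques Q_y, because 2a − 1 > m − 1. This would put a vertex in three of these cliques, or give x degree at least six. Neither is possible.

*Condition (b).* A ball of radius three in Γ* is covered by at most 2·6² of the cliques Q_x. So every ball of radius three in D has at most 72m < β vertices.

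*Condition (c).* An edge between two K_m-components creates (B1), with D₀ supplying the seed if one is needed. An edge from a K_m-component to Q_x creates (B2), with R the ball about x. The other K_m-components supply the 79 extra cliques.

Now take valid graphs Γ₁ and Γ₂ with |V(Γ₂)| = |V(Γ₁)| + 2. Both are 5-regular, so |V(Γ₂*)| − |V(Γ₁*)| = 2m − 7. This is coprime to m. Hence the orders of the graphs

$$D_0=(m-j)\Gamma_1^*\sqcup j\Gamma_2^*\qquad(0\le j<m)$$

cover all residues modulo m. By Propositions 7 and 8, sat(n,F)/n and sat(n,F′)/n both tend to c.

### 5.4 If no periodic tiling exists

Work in either system. Suppose n is large and some saturated graph has at most (c + ε)n edges. Take D from Proposition 7. By properties 1 and 3, D contains no basic obstruction.

Call an (m−1)-clique of D a *bag*. Suppose two bags share j vertices, where 2 ≤ j ≤ m − 3. If j ≥ m/3 − 1, their union contains (O1) by Observation 4. Otherwise it contains (O2). Thus distinct bags share 0, 1 or m − 2 vertices.

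Call a bag *active* if it shares exactly one vertex with some other bag.

**Claim.** *There is no active bag.*

By (O3), an active bag shares m − 2 vertices with no bag. So every other bag that meets an active bag does so in exactly one vertex, and is itself active. By (O4), no vertex lies in three active bags.

Let Γ be the intersection graph of the active bags. It has maximum degree at most five. Indeed, six neighbours of a bag could be made pairwise disjoint by deleting at most five vertices from each, and this would give (O5).

Let Q be an active bag, and choose z ∈ Q lying in no other bag. Then z lies in no K_m in D. So the bridge piece supplied for z by property 2 has type (B2), with v = z. Thus D contains R* for some R ∈ ℛ, and the clique of its root is Q.

The cliques of this copy of R* are active bags, and two of them meet exactly when the corresponding vertices of R are adjacent. So R is an induced subgraph of Γ, rooted at Q. Its vertices at distance less than ρ from the root already have degree five, so R is the whole ball of radius ρ about Q.

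Hence Γ is valid if it is nonempty. By Lemma 11 it must be empty, which proves the claim.

*The graph F′.* Here every bridge piece, with its bridge removed, contains two (m−1)-cliques sharing exactly one vertex. So property 2 contradicts the claim. Therefore sat(n,F′) > (c + ε)n for all large n.

*The graph F.* By the claim, property 2 can supply only (B1). So every vertex of D lies in a K_m. Suppose two distinct m-cliques share j ≥ 1 vertices. If j ≤ 2, delete an unshared vertex from each. If j ≥ 3, delete a different shared vertex from each. In both cases we obtain two bags sharing between 1 and m − 3 vertices, which is impossible.

Thus the m-cliques partition V(D), and n ≡ s (mod m). So sat(n,F) > (c + ε)n for all large n ≢ s (mod m).

On the other hand, Proposition 8 applies to F with D₀ empty, since every piece has a component with more than m vertices. It gives sat(n,F) ≤ cn + O(1) for n ≡ s (mod m). Hence sat(n,F)/n diverges. This proves Theorems 10 and 3. ∎

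**Remark.** In all our examples only the leading constant oscillates. We do not settle Behague's question [1, Question 7] of whether, for r ≥ 3, a single r-graph can have saturation number O(n) along one sequence and Ω(n^{r−1}) along another. Further open problems are collected in [7].
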